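# The Gaussian free field limit for every convex gradient potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the real-valued ∇φ interface model in dimension $d\ge2$ with an arbitrary convex nearest-neighbour potential. The potential may have flat parts, corners, linear growth and hard walls. At every admissible slope we prove variance bounds of Gaussian order and convergence to a Gaussian free field. The covariance is given by the Hessian of the surface tension, which we show is continuous and positive definite. In particular, uniformly random real Lipschitz functions are localized for $d\ge3$.

## 1. Results

Let $d\ge2$, and let $V_1,\dots,V_d:\mathbb R\to(-\infty,\infty]$ be convex and lower semicontinuous. Assume that the interior $I_i$ of $\{V_i<\infty\}$ is nonempty and that $V_i$ is not an affine function on $\mathbb R$. Put $I=\prod_i I_i$.

On $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, write $e=(x,i)$ for the edge from $x$ to $x+e_i$, and $\eta_e=\nabla\varphi(e)=\varphi(x+e_i)-\varphi(x)$. For $u\in I$ define
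$$\mu_{N,u}(d\varphi)=\frac1{Z_N(u)}\exp\Big(-\sum_{x,i}V_i(u_i+\eta_{x,i})\Big)\prod_{x\ne0}d\varphi(x),\qquad \varphi(0)=0,$$
and $\sigma_N(u)=-N^{-d}\log Z_N(u)$.

**Theorem 1.** For each $u\in I$ there is $C$ such that, for all $N\ge3$ and all $C^1$ functions $F$ of $(\eta_e)$ with bounded gradient,
$$\operatorname{Var}_{\mu_{N,u}}F\le C\sum_e\|\partial F/\partial\eta_e\|_{L^3(\mu_{N,u})}^2 .$$

Take $F=\sum_e a_e\eta_e$, with $a$ the unit current from $0$ to $x$. This gives $\operatorname{Var}\varphi(x)\le C$ for $d\ge3$, and $\operatorname{Var}\varphi(x)\le C\log(2+|x|)$ for $d=2$.

**Theorem 2.** The surface tension $\sigma=\lim_N\sigma_N$ exists on $I$. It is $C^2$, and $D^2\sigma$ is positive definite everywhere on $I$.

Let $\mathcal M$ be $\mathbb R^d/\mathbb Z^d$ or $\mathbb R^d$. For $f\in C_c^\infty(\mathcal M;\mathbb R^d)$ and a quadratic form $A$, set
$$X_L(f)=L^{-d/2}\sum_{x,i}f_i(x/L)\eta_{x,i},\qquad Q_A(f)=\sup_{h\in C_c^\infty(\mathcal M)}\int\big(2f\cdot\nabla h-A(\nabla h)\big).$$
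For positive definite $A$, $Q_A(f)$ is the variance of $\int f\cdot\nabla\Phi$, where $\Phi$ is the Gaussian free field with covariance $(-\operatorname{div}A\nabla)^{-1}$.

**Theorem 3.** Let $u\in I$ and $A=D^2\sigma(u)$.

(a) For $\mathcal M=\mathbb R^d/\mathbb Z^d$, the law of $X_N(f)$ under $\mu_{N,u}$ converges to $\mathcal N(0,Q_A(f))$.

(b) For $\mathcal M=\mathbb R^d$, the same holds for $X_L(f)$ as $L\to\infty$, under any infinite-volume weak limit point of the laws of $\eta$ under $\mu_{N,u}$.

### Previous results

Localization for general potentials was conjectured by Brascamp, Lieb and Lebowitz [BLL]. Universality of the free field limit is a long-standing problem; see [Sh, §10.1] and [MP, §1.3].

*Scaling limit.* It is known in the following cases.

- $0<c\le V''\le C$ [NS, GOS, Mi]. The upper bound was relaxed in [AT].
- Certain Gaussian mixtures [BS], and $V(t)=|t|$ [AW2], at zero slope.
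- Even $C^2$ potentials with $V'(t)\ge ct$ for $t\ge0$ and $V''$ bounded, at zero slope [BCS]. That paper also surveys perturbative nonconvex results.
- The hammock potential ($0$ on $[-1,1]$, $+\infty$ elsewhere) on the planar triangular lattice without tilt [O].

*Localization.* Beyond uniform convexity, it is known for even convex $V$ with $V''>0$ almost everywhere [MP], for $C^2$ convex $V$ with $V''\asymp|t|^{r-2}$ at infinity, $r>2$ [D], and for even potentials satisfying a quantitative strict monotonicity condition [Se]. None of these covers the hammock.

*Surface tension.* Strict convexity is due to Sheffield [Sh]. The $C^2$ property is known for uniformly convex potentials [AW1, AD].

Theorems 1–3 remove all smoothness, growth, symmetry, curvature and zero-slope assumptions in the convex case. To my knowledge, Theorems 1 and 3 are new already for the untilted hammock in $d\ge3$, and Theorems 2 and 3 are new already for $V(t)=t^4$. We do not treat Dirichlet boundary conditions or nonconvex potentials.

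### Method

We start from an idea of Zambotti [Z]. He approximates a singular convex potential by smooth ones and controls the integration-by-parts measures uniformly in *total variation*, with no uniform bound on second derivatives. Here such a bound, together with log-concavity, yields Peierls estimates at every slope. From these we obtain coercivity and homogenization of the Helffer–Sjöstrand energy used in [NS].

Sparseness of bad edges is also used in [MiP, MP, O]. In [O] it is combined with Lipschitz extensions and an $\ell^{3/2}$ estimate for the planar hammock. Our cluster deformations are in the spirit of Richthammer's method as used in [MiP]. Section 6 uses De Giorgi's cutoff technique, and Section 7 uses Stein's characterization of the Gaussian law.

## 2. Preliminaries

We use the following standard facts.

**(F1)** Marginals of log-concave functions are log-concave (Prékopa). A real log-concave variable $Y$ has exponential tails on the scale $E|Y|$ (Borell).

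**(F2)** A log-concave vector $Y$ satisfies $\operatorname{Var}F(Y)\le C\,E|Y-EY|^2\,E|\nabla F(Y)|^2$, with $C$ universal [KLS, B].

**(F3)** An isotropic log-concave density on $\mathbb R^k$ is at least $c_k$ on the ball of radius $c_k$ about $0$ [LV, Theorem 5.14].

**(F4)** If $e^{-H}dx$ is a probability measure with $H$ smooth, the functions $\Delta G-\nabla H\cdot\nabla G$, $G\in C_c^\infty$, are dense in the mean-zero subspace of $L^2$ [CFM].

### Approximation

Adding a linear function to $V_i$ leaves $\mu_{N,u}$ unchanged and adds a linear function to $\sigma_N$. So assume $V_i(t)\to\infty$ as $|t|\to\infty$. When $u$ is fixed, we also translate so that $u=0$ and $V_i(0)=0$.

Call $(N_n,V^n)$ *admissible* if:

- $N_n\to\infty$;
- each $V_i^n$ is smooth and convex, has bounded second derivative, and vanishes at $0$;
- $V_i^n\to V_i$ pointwise off $\partial I_i$.

Call it *tame* if also $(V_i^n)''\le N_n^{3d+4}$ for large $n$.

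By convexity, for large $n$ we have $V_i^n(t)\ge c|t|-C$. Also $V_i^n$ and its derivative are uniformly bounded on each compact subset of $I_i$, and the derivative converges almost everywhere there.

An example is given by $V_i^{(M)}(t)=\inf_s\{V_i(s)+M|t-s|\}$. Let $\tilde V_i^{(M)}$ be its mollification at scale $M^{-2}$. Then $|\tilde V_i^{(M)}-V_i^{(M)}|\le1/M$ and $(\tilde V_i^{(M)})''\le CM^3$.

**Convention.** When an admissible sequence is fixed, we write $N,V$ for $N_n,V^n$, and $V_e=V_i$ for $e=(x,i)$. We put $H=\sum_eV_e(\eta_e)$ and write $P,E$ for the measure proportional to $e^{-H}$. The intervals $I_i$ always refer to the limit potential. Statements hold for large $n$, with constants independent of $n$. Translation invariance gives $E\eta_e=0$.

### Calculus

Functions of $\varphi$ are taken invariant under adding constants. Put $\partial_x=\partial/\partial\varphi(x)$ and $D=(\partial_x)_x$. Let $E_\Lambda$ denote conditional expectation given $\varphi$ outside $\Lambda$, modulo constants. Write $B_r(x)$ for the lattice box $x+[-r,r]^d$, $B_r=B_r(0)$, and $\ell_p(x)=p\cdot x$.

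A *periodic field* is a family $U=(U_x(\varphi))_{x\in\mathbb T_N}$ of smooth bounded functions with bounded derivatives. A *field* is $\ell_p$ plus a periodic field. Define
$$\delta U=\sum_eV_e'(\eta_e)\nabla U(e)-\sum_x\partial_xU_x,$$
$$\mathcal B(U,W)=E\Big[\sum_{x,y}\partial_yU_x\,\partial_xW_y+\sum_eV_e''(\eta_e)\nabla U(e)\nabla W(e)\Big],$$
$$\mathfrak e_x(U)=|DU_x|^2+\sum_iV_i''(\eta_{x,i})\nabla U(x,i)^2,\qquad \mathcal E(U)=\sum_xE\,\mathfrak e_x(U).$$
For periodic $W$, integration by parts gives
$$E[F\,\delta W]=E\sum_xW_x\partial_xF,\qquad E[\delta U\,\delta W]=\mathcal B(U,W).\tag{2.1}$$
If $W$ is supported in $\Lambda$, then $E_\Lambda\delta W=0$.

For $U=\ell_p+DG$ we have $\mathcal B(U,U)=\mathcal E(U)$. Hence (F4) gives
$$\operatorname{Var}F=\sup_{U=DG,\ G\in C_c^\infty}\Big\{2\sum_eE\Big[\frac{\partial F}{\partial\eta_e}\nabla U(e)\Big]-\mathcal E(U)\Big\}.\tag{2.2}$$

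Let $A_n\ge0$ be the Hessian at slope $0$ of the finite-volume surface tension of $(N_n,V^n)$. For every $W$ equal to $\ell_p$ plus a periodic field,
$$N^dA_n(p)=\mathcal B(W,W)-\operatorname{Var}\delta W=\inf_{G\in C_c^\infty}\mathcal E(\ell_p+DG).\tag{2.3}$$
For $W=\ell_p$ the first equality is direct differentiation. By (2.1), the middle expression does not depend on the periodic part of $W$. The second equality then follows from (F4).

## 3. A priori estimates

Fix an admissible sequence.

**Lemma 4.** All moments of $\eta_e$ are bounded, and $E[(1+|\eta_e|)|V_e'(\eta_e)|]\le C$. If the edge set $S$ is a forest, the density of $(\eta_e)_{e\in S}$ is at most $C^{|S|}$.

*Proof.* Scaling $\varphi$ gives $\sum_eE[\eta_eV_e'(\eta_e)]=N^d-1$. We also have $tV'(t)\ge V(t)\ge c|t|-C$ and $|V'(t)|\le C+C|tV'(t)|$. Translation invariance and (F1) prove the first two claims. This argument also applies to the unmollified potentials $V^{(M)}$.

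In particular $E|\partial_xH|\le C$. That is, the derivative of $P$ in each coordinate direction has bounded total variation.

Root each tree of $S$. Let $\pi$ be the joint density of the $k=|S|$ variables $\varphi(x)-\varphi(\text{root of }x)$, with $x$ not a root. These are a unimodular linear image of $(\eta_e)_{e\in S}$. Each partial derivative of $\pi$ has total variation at most $C$, which settles $k=1$.

For $k\ge2$ put $q=k/(k-1)$. The Gagliardo–Nirenberg inequality gives $(\int\pi^q)^{k-1}\le\prod_j\|\partial_j\pi\|_{TV}\le C^k$. Log-concavity gives $\pi(y_0+y/q)^q\ge\pi(y_0+y)\pi(y_0)^{q-1}$. Integrating in $y$, we get $\pi(y_0)\le q^{k(k-1)}(\int\pi^q)^{k-1}\le(3C)^k$. ∎

Put $s_i=EV_i'(\eta_{x,i})$ and $W_i(t)=V_i(t)-s_it$. The numbers $s_i$ are bounded.

**Lemma 5.** There are constants $r,\alpha,K_1>0$ with the following properties. For $e=(x,i)$ let $O_e=\{|\eta_{e'}|\le\alpha\text{ for all }e'\subset B_r(x)\}$. For $\Lambda\supset B_r(x)$ and bounded Lipschitz $F$,
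$$E_\Lambda[F^2;O_e]\le CE_\Lambda\big[|DF|^2+V_e''(\eta_e)F^2\big].\tag{3.1}$$
Moreover $W_i'(K_1)\ge c$ and $W_i'(-K_1)\le-c$.

*Proof.* Take $x=0$. Let $z^-<0<z^+$ solve $V_i(z^\pm)=1$. There are fixed $0<\rho<K$ such that $\rho\le|z^\pm|\le K$ and $[-\rho,\rho]\subset I_j$ for all $j$. On $[z^-,z^+]$ the function $V_i$ is bounded, and $\int_{z^-}^{z^+}V_i''\ge2/K$.

Put $\beta=\rho/K$ and
$$w(y)=\pm\tfrac12\big(1-\beta\operatorname{dist}_1(y,\{0,e_i\})\big)_+,$$
with sign $+$ exactly when $y_i\ge1$. Then $\nabla w(e)=1$. Other edges crossing the same hyperplane have $\nabla w\in[0,1-\beta]$, and all remaining edges have $|\nabla w|\le\beta/2$.

Limit points of $z^\pm$ lie in $\overline{I_i}$. So for $e'=(y,j)\ne e$ and $t\in[z^-,z^+]$, the number $t\nabla w(e')$ lies in a fixed compact subset of $I_j$. Choose $r$ so that $w$ is supported in $B_{r-1}$, and choose $\alpha<\rho$ small.

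Consider a line in direction $w$ that meets $O_e$, parametrized by $t=\eta_e$. By the preceding paragraph, $H$ has bounded oscillation on its segment $t\in[z^-,z^+]$. This segment contains the intersection of the line with $O_e$. On the segment,
$$\sup F^2\le C\int\big((\partial_tF)^2+V_i''F^2\big)dt.$$
Integration over lines proves (3.1). It also shows that the density of $\eta_e$ is at least $cP(O_e)$ on $[z^-,z^+]$.

The vector $(\eta_{e'})_{e'\subset B_r}$ is centred and log-concave, with bounded covariance. So (F3) gives $P(O_e)\ge c$. Therefore
$$E|W_i'(\eta_e)|\ge c\int_{z^-}^{z^+}|W_i'|\ge c\max_\pm W_i(z^\pm)\ge c.$$
Since $EW_i'(\eta_e)=0$, both its positive and negative parts have mean at least $c/2$. By Lemma 4, the event $|\eta_e|>K_1$ contributes at most $C/K_1$ to these means. Take $K_1$ large and use that $W_i'$ is increasing. ∎

For small $\kappa>0$ define the compact interval
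$$J_i(\kappa)=\{t:\ |t|\le\log(1/\kappa),\ \operatorname{dist}(t,\mathbb R\setminus I_i)\ge\kappa\}.$$
An edge $(x,i)$ is *$\kappa$-regular* if $\eta_{x,i}\in J_i(\kappa)$, and *$\kappa$-irregular* otherwise.

**Lemma 6.** There are $C,c>0$ such that, for every small $\kappa$, all $n\ge n_0(\kappa)$ and every edge set $S$,
$$P(\text{all edges of }S\text{ are }\kappa\text{-irregular})\le C\kappa^{c|S|}.$$
For $e\notin S$, the same bound holds for the density of the measure $P(\eta_e\in dt,\text{ all edges of }S\text{ are }\kappa\text{-irregular})$.

*Proof.* Note that $H=\sum_eW_e(\eta_e)$. For real numbers $a=(a_e)$ put
$$Y_a=\exp\sum_e\big(W_e(\eta_e)-W_e(\eta_e+a_e)\big).$$
By (F1), $a\mapsto EY_a$ is log-concave. Its gradient at $0$ vanishes, by the choice of $s_i$. Hence $EY_a\le1$.

Let $q(a,t)$ be the density of $E[Y_a;\eta_e\in dt]$. It is jointly log-concave, so
$$q(a,t)^{1/2}q(0,s)^{1/2}\le q\big(a/2,(t+s)/2\big).$$
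Integrate in $s$. The right side gives at most $2$. Since $q(0,\cdot)\le C$ is a probability density, $\int q(0,s)^{1/2}ds\ge c$. Thus $q(a,t)\le C$ for all $a,t$.

Let $t_i^+=\sup I_i+\kappa$ if this is finite, and $t_i^+=\log(1/\kappa)$ otherwise. Define $t_i^-$ symmetrically. An irregular gradient is within $\kappa$ of $\partial I_i$, or above $t_i^+$, or below $t_i^-$. One of these alternatives holds on some $S'\subset S$ with $|S'|\ge|S|/3$. There are at most $3\cdot2^{|S|}$ choices.

For the first alternative, take a spanning forest of $S'$, or a spanning forest of $S'\cup\{e\}$ containing $e$. It has at least $|S'|/(4d)$ edges from $S'$. Lemma 4 gives the bound $C(C\kappa)^{|S'|/(4d)}$.

For the second, define $a$ on $S'$ by $a_{x,i}=-\kappa/2$ if $\sup I_i<\infty$ and $a_{x,i}=-t_i^+/2$ otherwise. Set $a=0$ off $S'$. In the former case $W_i'(\sup I_i+\kappa/2)\to\infty$ as $n\to\infty$. In the latter case Lemma 5 applies. So $Y_a\ge\kappa^{-c|S'|}$ on the event in question, and we use $EY_a\le1$ or $q\le C$.

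The third alternative is symmetric. For small $\kappa$, factors $C^{|S|}$ are absorbed by decreasing $c$. ∎

## 4. Coercivity and proof of Theorem 1

Fix a small $\kappa_1$, and then a large multiple $R_0$ of $4$. Put $\kappa_2=\exp(-\sqrt{R_0})$. Call $e=(x,i)$ *flexible* if:

- all edges in $B_{R_0}(x)$ are $\kappa_2$-regular;
- every self-avoiding path of $R_0/2$ edges in $B_{R_0}(x)$ has at least $R_0/4$ edges that are $\kappa_1$-regular.

A *chain* is a sequence of edges in which consecutive edges lie on a common plaquette.

**Lemma 7.** (i) For $\Lambda\supset B_{R_0}(x)$, inequality (3.1) holds with $O_e$ replaced by $\{e\text{ is flexible}\}$.

(ii) For $L\le N/4$, the probability that a chain of non-flexible edges starts at $e$ and leaves $B_{L/2}(x)$ is at most $C\exp(-cL)$.

*Proof.* (i) Take $x=0$ and $\varphi(0)=0$, and suppose $e$ is flexible. Write $J_j(\kappa_2)=[-a_j,b_j]$ and set
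$$\Delta^+(y)=\sum_j\big[b_j(y_j-r)_++a_j(-y_j-r)_+\big],$$
$$\Delta^-(y)=-\sum_j\big[a_j(y_j-r)_++b_j(-y_j-r)_+\big].$$
On $B_r$ we have $|\varphi|\le dr\sqrt{R_0}$. Follow a shortest path from $B_r$ to a boundary point of $B_{R_0}$. Each increment of $\varphi$ lies between the increments of $\Delta^-$ and $\Delta^+$. On at least $R_0/4$ steps it does so with margin $\kappa_1/2$. For large $R_0$ we conclude that $\Delta^-\le\varphi\le\Delta^+$ on the boundary of $B_{R_0}$.

Let $\varphi'=\max(\Delta^-,\min(\varphi,\Delta^+))$ in $B_{R_0}$, and $\varphi'=\varphi$ outside. Then $\varphi'=\varphi$ on the boundary and $\varphi'=0$ on $B_r$. All edges in $B_{R_0}$ are $\kappa_2$-regular for $\varphi'$.

Round $\varphi'-\varphi$ to a sufficiently fine grid. This gives a function $w$ from a fixed finite set, supported in $B_{R_0-1}$, such that $\varphi+w\in O_e$ and $H$ has bounded oscillation on the segment $[\varphi,\varphi+w]$. Now use
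$$F(\varphi)^2\le2F(\varphi+w)^2+C\int_0^1|DF(\varphi+tw)|^2dt.$$
Change variables for each $w$ separately, and apply (3.1).

(ii) Tile space by cubes of side $R_0$. Call a cube bad if it contains the base point of a non-flexible edge. The $R_0$-neighbourhood of a bad cube contains either a $\kappa_2$-irregular edge, or $R_0/4$ edges that are $\kappa_1$-irregular and lie on one path of length $R_0/2$.

Given $k$ bad cubes with disjoint neighbourhoods, at least half have a witness of the same type. By Lemma 6, the probability that $k$ given such cubes are bad is at most
$$C\Big[CR_0^d\big(\kappa_2^c+(4d)^{R_0/2}\kappa_1^{cR_0/4}\big)\Big]^{k/2}.$$
Choose $\kappa_1$ with $(4d)^2\kappa_1^c<1$. The bracket then tends to $0$ as $R_0\to\infty$.

A chain as in (ii) gives a self-avoiding path of order $L/R_0$ bad cubes. A fixed fraction of them have disjoint neighbourhoods. A union bound over these paths finishes the proof. ∎

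**Proposition 8.** Every periodic field satisfies $\sum_e\|\nabla U(e)\|_{3/2}^2\le C\mathcal E(U)$.

*Proof.* Fix $e=(x,i)$. Use the scales $L=4R_0,8R_0,\dots$ up to $N/4$, with $\Lambda=B_L(x)$. Let $\Omega_L$ be the event that the conditional probability $P_\Lambda$ of the event in Lemma 7(ii) is at most $1/2$. Then $P(\Omega_L^c)\le C\exp(-cL)$. Add a last scale $L=N$, with $\Lambda=\mathbb T_N$ and $\Omega_N$ the whole space.

Put
$$v_L=1+\sum_{e'\text{ meeting }\Lambda}E_\Lambda\eta_{e'}^2,\qquad m_L=\sum_{y\in\Lambda}E_\Lambda\mathfrak e_y(U).$$
Call a quantity *controlled* if its absolute value is at most $CL^C(v_Lm_L)^{1/2}$. We claim that $(E_\Lambda\nabla U(e)^2)^{1/2}$ is controlled on $\Omega_L$.

Fix an outside configuration in $\Omega_L$, and put $\bar U=E_\Lambda U$. By (F2), the conditional standard deviation of $\nabla U(e')$ is controlled for each $e'\subset\Lambda$. It remains to control $\nabla\bar U(e)$.

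Let $t$ lie strictly between the values of $\bar U$ at the ends of $e$. Consider the edge boundary of $\{\bar U>t\}$. Let $\gamma$ be its chain-connected component containing $e$; at the last scale, let $\gamma$ be the entire edge boundary. We show that $\nabla\bar U(e')$ is controlled for some $e'\in\gamma$ lying in $\Lambda$.

*Case 1: $L<N$ and $\gamma$ leaves $B_{L/2}(x)$.* Choose a self-avoiding chain in $\gamma$ from $e$, stopped when it first leaves this box. By the definition of $\Omega_L$, one of its edges $e'$ is flexible with conditional probability at least $cL^{-d}$. Apply Lemma 7(i) with $F=\nabla U(e')$. Together with the standard deviation bound, this controls $\nabla\bar U(e')$.

*Case 2: $L=N$, or $\gamma\subset B_{L/2}(x)$.* There is a function $w$ supported in $\Lambda$, with $|w|\le CL$, such that $\nabla w=\pm1$ on $\gamma$ and $\nabla w=0$ elsewhere. For $L=N$, take $w=1_{\{\bar U>t\}}$. Otherwise, the restriction of $\nabla1_{\{\bar U>t\}}$ to $\gamma$ has zero circulation around every plaquette. So it is a gradient on $\mathbb Z^d$, and its potential is constant outside $B_{L/2}(x)$ because $d\ge2$.

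For a probability density $\exp(-v)$ on $\mathbb R$, with $v$ smooth and convex and $v''$ bounded, every bounded Lipschitz $F$ satisfies
$$EF^2\le C\operatorname{Var}(s)\,E[(F')^2+v''F^2],\tag{4.1}$$
where $s$ is the coordinate. Indeed, let $G$ be the mean-zero primitive of $F$. Then $EF^2=E[G(v'F-F')]$ and $E(v'F-F')^2=E[(F')^2+v''F^2]$. Apply Cauchy–Schwarz, and (F2) to $G$.

Use (4.1) on lines in direction $w$, with $F=\min_{e'\in\gamma}|\nabla U(e')|$. On such a line $v''=\sum_{e'\in\gamma}V_{e'}''(\eta_{e'})$, and the coordinate is $\pm\eta_e$ up to a constant. Take square roots and average over lines using Cauchy–Schwarz. This shows that $E_\Lambda F$ is controlled. Hence so is $\min_{e'\in\gamma}|\nabla\bar U(e')|$.

In both cases, $t$ lies between the values of $\bar U$ at the ends of an edge of $\Lambda$ whose increment is controlled. There are at most $CL^d$ edges, so $\nabla\bar U(e)$ is controlled. This proves the claim.

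Finally, decompose according to the first scale at which $\Omega_L$ occurs, and use Hölder's inequality with $\frac23=\frac12+\frac16$. Every fixed moment of $v_L$ is polynomially bounded in $L$. We obtain
$$\|\nabla U(e)\|_{3/2}\le C\sum_L\exp(-cL)\,(Em_L)^{1/2}.$$
Square and sum over $e$. ∎

**Proof of Theorem 1.** Along an admissible sequence, the inequality follows from (2.2), Hölder's inequality and Proposition 8.

Suppose it fails for the original potential. Then for each $n$ some pair $(N_n,F_n)$ violates it with constant $n$. By (F2), $N_n\to\infty$. By dominated convergence, the violation persists for $\tilde V^{(M_n)}$ with $M_n\ge n$ large enough. Up to additive constants this is an admissible sequence, a contradiction. ∎

## 5. Test fields and the effective matrix

From now on the sequence is tame. Deterministic fields may have unbounded energy, because $V''$ blows up at a wall. We therefore average them over clusters of irregular edges.

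Fix a small $\kappa$. Choose smooth $\theta_i:\mathbb R\to[0,1]$ equal to $0$ on $J_i(\kappa)$ and to $1$ off $J_i(\kappa/2)$. Given $\varphi$, open the edges independently with probabilities $\theta_i(\eta_{x,i})$. Write $E_\omega$ for this auxiliary expectation and $\mathcal C_x$ for the open cluster of $x$.

Let $\mathcal K_x\supset\mathcal C_x$ be the vertex set of the cluster of $x$ formed by $\kappa$-irregular edges. Put
$$r_x=\max\{|\mathcal K_y|:y=x,x+e_1,\dots,x+e_d\},$$
$$\Gamma_x^2=r_x^5\Big(1+\sum_iV_i''(\eta_{x,i})\,1\{\eta_{x,i}\in J_i(\kappa/2)\text{ or }r_x>\sqrt N\}\Big).$$
For $\kappa$ small enough,
$$E[\Gamma_x^2;r_x>k]\le C\exp(-ck),\qquad k\ge0.\tag{5.1}$$
To see this, count connected edge sets and use Lemma 6. For the term with $\eta_{x,i}\in J_i(\kappa/2)$, use the density version of that lemma and $\int_{J_i(\kappa/2)}V_i''\le C$. For the term with $r_x>\sqrt N$, use tameness.

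Differentiating the edge probabilities shows that, for any function $\Psi$ of clusters,
$$|\partial_yE_\omega\Psi(\mathcal C_x)|\le C\,1\{y\in\mathcal K_x\}\operatorname{osc}\Psi.\tag{5.2}$$
The oscillation is over connected subsets of $\mathcal K_x$ containing $x$.

Let $h$ be a deterministic field. Write $h(\mathcal C)$ for its average over $\mathcal C$, lifting small clusters to $\mathbb Z^d$. For $m\le\sqrt N$ define
$$\Pi^mh(x)=h(x)+E_\omega\big[1\{|\mathcal C_x|\le m\}(h(\mathcal C_x)-h(x))\big],\qquad \Pi=\Pi^{\sqrt N}.$$
If $h$ is 1-Lipschitz within distance $r_x+1$ of $x$, then
$$|\Pi h(x)-h(x)|+|\nabla\Pi h(x,i)|\le Cr_x,\qquad |\partial_y\Pi h(x)|\le C|\mathcal K_x|\,1\{y\in\mathcal K_x\}.\tag{5.3}$$
Moreover, $\nabla\Pi h(x,i)=0$ unless $\eta_{x,i}\in J_i(\kappa/2)$ or $r_x>\sqrt N$.

Write $T(h)=\delta\Pi h=\sum_x\tau_x(h)$ and $\mathcal B(\Pi h,\Pi h)=\sum_xEb_x(h)$, where
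$$\tau_x(h)=\sum_iV_i'(\eta_{x,i})\nabla\Pi h(x,i)-\partial_x\Pi h(x),$$
$$b_x(h)=\sum_y\partial_y\Pi h(x)\,\partial_x\Pi h(y)+\sum_iV_i''(\eta_{x,i})\nabla\Pi h(x,i)^2 .$$
For 1-Lipschitz $h$, both $|b_x(h)|$ and $\mathfrak e_x(\Pi h)$ are at most $C\Gamma_x^2$.

Define $\tau_x^m$ like $\tau_x$, using $\Pi^m$ and replacing $V_i'$ by $V_i'1_{J_i(\kappa/2)}$. It is bounded, depends only on the edges in $B_{m+2}(x)$, and equals $\tau_x$ when $r_x\le m$. So $\|\tau_x-\tau_x^m\|_2\le C\exp(-cm)$ for 1-Lipschitz $h$.

For a box $\Lambda$ of radius $R$ put
$$g_\Lambda(h)=T(h)-E_\Lambda T(h),\qquad g_\Lambda^m(h)=\sum_x\big(\tau_x^m(h)-E_\Lambda\tau_x^m(h)\big).$$
The function $g_\Lambda^m$ depends only on edges within distance $2m+4$ of $\Lambda$. The norm of $\tau_x-E_\Lambda\tau_x$ decays exponentially in $\operatorname{dist}(x,\Lambda)$. Hence, for 1-Lipschitz $h$,
$$\|g_\Lambda(h)\|_2\le CR^d,\qquad \|g_\Lambda(h)-g_\Lambda^m(h)\|_2\le C(R+m)^d\exp(-cm).\tag{5.4}$$

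A *test observable* is a smooth bounded function of finitely many $\eta_e$, with bounded gradient, that does not depend on $n$.

**Lemma 9.** Fix $\Lambda$. Let $Y$ be a coefficient of one of the quadratic forms $p\mapsto b_0(\ell_p)$ and $p\mapsto g_\Lambda(\ell_p)^2$. For each $\varepsilon>0$ there are a test observable $G$ and a constant $C_\varepsilon$ such that, for large $n$ and all Lipschitz $F$ with $|F|\le1$,
$$|E[FY]-E[FG]|\le\varepsilon+C_\varepsilon E|\partial_0F|,\tag{5.5}$$
$$E[|F|\,\Gamma_0^2]\le\varepsilon+C_\varepsilon E\big[|F|+|\partial_0F|\big].\tag{5.6}$$
For two tame sequences with the same limit potential and the same $\theta$, one can use the same $G$.

*Proof.* Call a sequence $G_n$ *convergent* if it is uniformly bounded, depends on the gradients in a fixed box, and converges for Lebesgue-almost every configuration in that box with gradients in the $I_i$. By Lemmas 4 and 6, a convergent sequence can be approximated in $L^1(P)$ by a test observable, for large $n$. The approximation is determined by the almost everywhere limit.

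For fixed $m$, the functions $\tau_x^m(\ell_p)$ are convergent. So are their conditional expectations $E_\Lambda$, by dominated convergence in the defining integrals. With (5.4), this handles the coefficients of $g_\Lambda^2$. The first sum in $b_0$ is handled by replacing $\Pi$ by $\Pi^m$.

The remaining terms have the form $V_e''(\eta_e)k$, where $e=(0,i)$ and $k$ is a product of two factors $\nabla\Pi\ell_{e_j}(e)$. Replace $\Pi$ by $\Pi^m$, and multiply by a smooth cutoff $\zeta$ with these properties:

- $\zeta=1$ when $e$ is $\kappa/2$-regular and the other edges at $0$ are $\kappa'$-regular;
- $\zeta=0$ unless $e$ is $\kappa/4$-regular and the other edges at $0$ are $\kappa'/2$-regular.

Call the result $\tilde k$. By (5.1) and the density version of Lemma 6, $E[V_e''|k-\tilde k|]$ is small if first $m$ is large and then $\kappa'$ is small.

Since $V_e''(\eta_e)=-\partial_0V_e'(\eta_e)$, integration by parts gives
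$$E[FV_e''\tilde k]=E\big[F\,V_e'\,(\partial_0\tilde k-\tilde k\,\partial_0H)\big]+E[\partial_0F\,V_e'\tilde k].$$
The multipliers of $F$ and $\partial_0F$ on the right are convergent sequences. This proves (5.5). The same computation with $\tilde k=\zeta$, together with (5.1), proves (5.6). All the almost everywhere limits above depend only on the limit potential and the cutoffs. ∎

Pass to a subsequence along which the limits
$$b(p)=\lim_nEb_0(\ell_p),\qquad \gamma_R(p)=\lim_n|B_R|^{-1}Eg_{B_R}(\ell_p)^2$$
exist for all $p$ and $R$.

We treat two settings together. Either $L=N$ and $\mathcal M=\mathbb R^d/\mathbb Z^d$, or $L\to\infty$, $N/L\to\infty$ and $\mathcal M=\mathbb R^d$. Let $h\in C_c^\infty(\mathcal M)$; in the first setting we also allow $h=\ell_p$. Put $h_L(x)=Lh(x/L)$.

Fix $R$ and put $m=\lfloor\sqrt R\rfloor$. Place boxes $\Lambda_j=B_R(z_j)$ on a maximal grid of spacing $2R+10m$ in the torus. Define
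$$g_j=g_{\Lambda_j}^m(\ell_{\nabla h(z_j/L)}),\qquad S=T(h_L)-\sum_jg_j.$$
We have $E_{\Lambda_j}g_j=0$, and $g_k$ does not depend on $\varphi|_{\Lambda_j}$ for $k\ne j$. So the $g_j$ are orthogonal, and
$$\operatorname{Var}T(h_L)-\operatorname{Var}S=\sum_j\big(2E[g_{\Lambda_j}(h_L)g_j]-Eg_j^2\big).$$

By (5.1) and (5.3), replacing $h_L$ by its tangent affine function changes $Eb_x$ by $O(1/L)$. It changes $g_{\Lambda_j}$ by $O_R(1/L)$ in $L^2$. Terms away from the support of $h_L$ decay exponentially. Using (5.4), we obtain as $n\to\infty$
$$L^{-d}\mathcal B(\Pi h_L,\Pi h_L)\to\int b(\nabla h),$$
$$L^{-d}\big(\operatorname{Var}T(h_L)-\operatorname{Var}S\big)=\vartheta_R\int\gamma_R(\nabla h)+o_n(1)+O\big(R^C\exp(-cm)\big).$$
Here $\vartheta_R=\big((2R+1)/(2R+10m)\big)^d\to1$.

Take $h=\ell_p$. By (2.3),
$$0\le\limsup_nA_n(p)\le b(p)-\vartheta_R\gamma_R(p)+o_R(1).$$
So the forms $\gamma_R$ are bounded. From now on $R\to\infty$ along a subsequence on which they converge, and we define
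$$A=b-\lim_R\gamma_R.$$
We have proved that $A\ge0$ and, for $h\in C_c^\infty(\mathcal M)$,
$$\limsup_nA_n(p)\le A(p),\qquad \lim_R\limsup_nL^{-d}\operatorname{Var}S=\int A(\nabla h).\tag{5.7}$$

## 6. The matching lower bound

Write $\nabla U(x)=(\nabla U(x,i))_i$.

**Proposition 10.** Let $U=U^n$ be fields with $\mathcal E(U)+\sum_e\|\nabla U(e)\|_{3/2}^2\le CL^d$. Let $\rho\in C_c(\mathcal M)$ be nonnegative with integral $1$. Then
$$\liminf_n\Big[L^{-d}\sum_x\rho(x/L)E\mathfrak e_x(U)-A\Big(L^{-d}\sum_x\rho(x/L)E\nabla U(x)\Big)\Big]\ge0.$$

*Proof.* We pass to subsequences freely.

**Step 1: recentring.** Choose $z$ with probability proportional to $\rho(z/L)$, independently of $\varphi$. Replace $U_x(\varphi)$ by $U_{x+z}(\varphi(\cdot-z))$, and include the average over $z$ in $E$. Integrations by parts are done with $z$ fixed.

Now $E\mathfrak e_x(U)$ and $\|\nabla U(x)\|_{3/2}$ are bounded uniformly in $x$. By uniform continuity of $\rho$ we may assume that, for fixed $x,y$,
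$$E\mathfrak e_x(U)\to\bar e,\qquad \|\partial_yU_x\|_2\to a(y-x),\qquad a\in\ell^2(\mathbb Z^d).$$
We may also assume that $\nabla U$ converges in law to a stationary integrable gradient field $\nabla\xi$ on $\mathbb Z^d$.

By the ergodic theorem, the averages of $\nabla\xi$ over $B_K$ converge in $L^1$ to a random vector $\mathsf P$. By uniform integrability, $E\nabla U(0)\to E\mathsf P$. We must prove $\bar e\ge A(E\mathsf P)$.

Let $p$ be the average of $\nabla U$ over $B_{K_n}$. Take $K_n\to\infty$ slowly enough that $(\nabla U,p)$ converges in law to $(\nabla\xi,\mathsf P)$. The sum defining $p$ telescopes, so
$$\|Dp\|_2\le C/K_n\to0.\tag{6.1}$$

For a bounded Lipschitz function $\alpha$ and a test observable $G$,
$$E[\alpha(p)G]-E\alpha(p)\,EG\to0.\tag{6.2}$$
Indeed, a fixed translation changes $p$ by $o(1)$ in $L^1$, and changes the law of $z$ by $o(1)$ in total variation. So we may replace $G$ by the average of its translates over $B_k$. By the variance inequality of Section 4, this average has variance $O(k^{-d})$. Let $k\to\infty$.

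Let $\Lambda=B_R$, and let $\bar U$ now denote the spatial average of $U$ over $\Lambda$. Then
$$\limsup_n\sum_{y\in\Lambda}\|\partial_y\bar U\|_2^2\le\big\|a*(|\Lambda|^{-1}1_\Lambda)\big\|_{\ell^2}^2=o_R(1),\tag{6.3}$$
$$\max_{x\in B_{R+1}}\lim_nE|U_x-\bar U-p\cdot x|=o(R).\tag{6.4}$$
For (6.4), let $\xi^k(x)$ be the average of $\xi$ over $B_k(x)$. Then $E|\xi(x)-\xi^k(x)|\le Ck$, and $E|\nabla\xi^k(x)-\mathsf P|\to0$ as $k\to\infty$, uniformly in $x$. Sum along paths, and let first $R$ and then $k$ tend to infinity.

**Step 2: a localized field.** Fix a small $\lambda>0$ and $\beta\in C_c^\infty(\mathbb R^d;[0,1])$. Constants may depend on $\beta$, but not on $\lambda$ or $R$. Put $q=\beta(p)p$ and $m=\lfloor\sqrt R\rfloor$. Choose:

- $\chi:\mathbb Z^d\to[0,1]$, equal to $1$ on $B_{(1-2\lambda)R}$ and $0$ off $B_{(1-\lambda)R}$, with $|\nabla\chi|\le C/(\lambda R)$;
- a smooth $\psi:\mathbb R\to\mathbb R$ with $0\le\psi'\le1$, $|\psi|\le2\lambda R$, and $\psi(t)=t$ for $|t|\le\lambda R$.

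Define
$$Z_x=E_\omega\Psi_x(\mathcal C_x),\qquad \Psi_x(\mathcal C)=\beta(p)\,1\{|\mathcal C|\le m\}\,\chi(\mathcal C)\,\psi\big(U_x-\bar U-\ell_p(\mathcal C)\big).$$
For large $R$, this periodic field is supported at distance at least $\lambda R/2$ from $\Lambda^c$.

Write $\ell_i=\ell_{e_i}$. For $x,y\in\Lambda$ and edges $e$ based in $\Lambda$, put
$$w_{xy}=\sum_iq_i\,\partial_y\Pi\ell_i(x)+\partial_yZ_x,\qquad w_e=\sum_iq_i\nabla\Pi\ell_i(e)+\nabla Z(e),$$
$$\mathfrak w_x^2=\sum_{y\in\Lambda}w_{xy}^2+\sum_iV_i''(\eta_{x,i})\,w_{(x,i)}^2.$$
We bound the average of $E\mathfrak w_x^2$ from above and from below.

**Step 3: upper bound.** Let $\mathcal G_x$ be the event that:

- $x\in B_{(1-3\lambda)R}$ and $r_x\le m$;
- $|U_{x'}-\bar U-p\cdot x'|\le\lambda R/2$ for $x'=x,x+e_1,\dots,x+e_d$.

We claim that
$$\mathfrak w_x\le\mathfrak e_x(U)^{1/2}+\Big(\sum_{y\in\Lambda}|\partial_y\bar U|^2\Big)^{1/2}+CR|Dp|+C\Gamma_x1_{\mathcal G_x^c}.\tag{6.5}$$

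We may assume $p\in\operatorname{supp}\beta$, since otherwise $\mathfrak w_x=0$. Consider the oscillation of $\Psi_x$ over the possible clusters of $x$ and the points $x+e_i$. If $r_x\le m$ it is at most $Cr_x$, because $|\psi||\nabla\chi|\le C$. If $r_x>m$ it is at most $CR\le Cr_x^2$.

The derivative $\partial_yZ_x$ has three parts. The first is $t\,\partial_y(U_x-\bar U)$ for some $t\in[0,1]$. The second is $O(R|\partial_yp|)$. The third comes from the edge probabilities and is bounded by (5.2).

Similarly, $\nabla Z(e)$ is the sum of a term bounded by $|\nabla U(e)|$ and a term coming from the change of cluster. The latter is $O(r_x^2)$, and it vanishes if $e$ is surely open. Together with (5.3), this proves (6.5) off $\mathcal G_x$.

On $\mathcal G_x$, the cutoff $\chi$, the truncation $\psi$ and the size restriction are all inactive for large $R$. The two cluster terms then cancel the terms involving $\Pi\ell_i$ exactly. This proves (6.5). The same computation gives $\|DZ_x\|_2\le CR$.

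Now let
$$F_x=\min\Big\{1,\frac2{\lambda R}\sum_{x'}|U_{x'}-\bar U-p\cdot x'|\Big\}.$$
By (6.1) and (6.4), $\limsup_nE[F_x+|\partial_xF_x|]=o_R(1)$, uniformly in $x\in\Lambda$. By (5.6) and (5.1),
$$\limsup_n|\Lambda|^{-1}\sum_{x\in\Lambda}E[\Gamma_x^2;\mathcal G_x^c]\le C\lambda+o_R(1).$$
Combining this with (6.1), (6.3) and (6.5), we get
$$\limsup_R\limsup_n|\Lambda|^{-1}\sum_{x\in\Lambda}E\mathfrak w_x^2\le\big(\sqrt{\bar e}+C\sqrt\lambda\big)^2.\tag{6.6}$$

**Step 4: lower bound.** Use $\sum_{x,y}w_{xy}^2\ge\sum_{x,y}w_{xy}w_{yx}$ and expand. We obtain
$$\sum_{x\in\Lambda}E\mathfrak w_x^2\ge\sum_{x\in\Lambda}Eb_x(\ell_q)+2\sum_i\mathcal B(\Pi\ell_i,q_iZ)+\mathcal B(Z,Z)-O(R^{d-1})-o_n(1).\tag{6.7}$$
Here $b_x(\ell_q)$ is the quadratic form $b_x(\ell_{\,\cdot})$ evaluated at $q$. The errors have three sources.

- Terms of $b_x$ with $y\notin\Lambda$ contribute $O(R^{d-1})$, by (5.1).
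- Cross terms $q_i\,\partial_y\Pi\ell_i(x)\,\partial_xZ_y$ with $x\notin\Lambda$ require $|\mathcal K_y|\ge\lambda R/2$. By (5.3) and Cauchy–Schwarz they contribute $O(R^C\exp(-c\lambda R))$.
- Terms with a derivative of $q$ contribute $o_n(1)$, by (6.1).

Put $g^i=g_\Lambda(\ell_i)$. Since $E_\Lambda\delta(q_iZ)=0$, formulas (2.1) and (6.1) give
$$\mathcal B(\Pi\ell_i,q_iZ)=E[g^i\,\delta(q_iZ)]=E[q_ig^i\,\delta Z]+o_n(1).$$
Also $\mathcal B(Z,Z)=E(\delta Z)^2$. Completing the square, the two $\mathcal B$ terms in (6.7) sum to at least $-E(\sum_iq_ig^i)^2-o_n(1)$.

By (5.5), (6.1) and (6.2), the factors $q_iq_j$ are asymptotically uncorrelated with $g^ig^j$ and with the coefficients of $b_x$. Therefore
$$\liminf_n|\Lambda|^{-1}\sum_{x\in\Lambda}E\mathfrak w_x^2\ge E\big[(b-\gamma_R)(\beta(\mathsf P)\mathsf P)\big]-o_R(1).$$
Compare with (6.6), and let $R\to\infty$ and then $\lambda\to0$. This gives $E\,A(\beta(\mathsf P)\mathsf P)\le\bar e$. Let $\beta\uparrow1$. Since $A\ge0$, Fatou's lemma and Jensen's inequality give $A(E\mathsf P)\le\bar e$. ∎

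## 7. Proofs of Theorems 2 and 3

**Proposition 11.** Along the subsequence chosen in Section 5, $A_n\to A$ and $A$ is positive definite. In both settings, $X=X_L(f)$ converges in law to $\mathcal N(0,Q_A(f))$.

*Proof.* **The Hessian.** Let $U$ be a near-minimizer in (2.3). Both $U$ and $\Pi\ell_p$ have energy $O(N^d)$. Proposition 8 applied to $U-\Pi\ell_p$, together with (5.3), verifies the hypothesis of Proposition 10. Taking $\rho=1$ gives $\liminf A_n(p)\ge A(p)$. With (5.7), $A_n\to A$.

**An integration by parts formula.** Let $h\in C_c^\infty(\mathcal M)$, and put $\hat S=L^{-d/2}S$. For fixed $R$ and smooth $\Phi$ with bounded derivative,
$$E[\hat S\,\Phi(X)]=E\Phi'(X)\int f\cdot\nabla h+o_n(1).\tag{7.1}$$
To prove this, note that $\partial_xX$ is $O(L^{-d/2-1})$ and vanishes outside $O(L^d)$ sites. Apply (2.1) to $T(h_L)$. By (5.3), replacing $\Pi h_L$ by $h_L$ costs $O(1/L)$, and what remains is the main term. For the other part of $S$,
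$$|E[g_j\Phi(X)]|\le C\|g_j\|_2\,\|X-E_{\Lambda_j}X\|_2\le C_RL^{-d/2-1}.$$
So the $g_j$ contribute $O_R(1/L)$ in total.

**The variance.** Take $\Phi(t)=t$ in (7.1), and use $\operatorname{Var}X\ge2E[\hat SX]-\operatorname{Var}\hat S$. By (5.7), $\liminf\operatorname{Var}X\ge Q_A(f)$.

The variance inequality of Section 4 then gives $Q_A(f)\le C\int|f|^2$. Taking $f=\nabla h/C$ yields $\int A(\nabla h)\ge C^{-1}\int|\nabla h|^2$. Plane waves on the torus show that $A$ is positive definite.

For the reverse bound, take near-maximizers $U$ in (2.2) for $F=L^{d/2}X$. By Proposition 8, they satisfy the hypothesis of Proposition 10. Along a subsequence, $y\mapsto E\nabla U(\lfloor Ly\rfloor)$ converges weakly in $L^2$ to some $v$. This limit is curl-free, and has mean zero in the torus setting. So it is an $L^2$ limit of gradients of test functions.

Apply Proposition 10 to the members of increasingly fine partitions of unity. This gives $\liminf L^{-d}\mathcal E(U)\ge\int A(v)$. Hence
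$$\limsup\operatorname{Var}X\le\int\big(2f\cdot v-A(v)\big)\le Q_A(f).$$

**Gaussianity.** We now have
$$\limsup_R\limsup_nE(X-\hat S)^2\le Q_A(f)-\int\big(2f\cdot\nabla h-A(\nabla h)\big).$$
Along a maximizing sequence of functions $h$, the right side tends to $0$ and $\int f\cdot\nabla h\to Q_A(f)$. By (7.1), every limit law of $X$ satisfies $E[X\Phi(X)]=Q_A(f)E\Phi'(X)$ for all $\Phi(t)=\exp(\mathrm i st)$. This differential equation for the characteristic function identifies the law as $\mathcal N(0,Q_A(f))$. ∎

It remains to return to the original potential and remove the subsequences.

**Lemma 12.** For the original potential, $\sigma_N(u)$ converges for each $u\in I$.

*Proof.* Normalize $u=0$, and choose $\rho>0$ with $[-\rho,\rho]\subset I_i$ for all $i$. Restricting to $|\varphi|\le\rho/2$ gives $Z_N\ge c^{N^d}$. Integrating along a spanning tree gives $Z_N\le C^{N^d}$.

Identify $\mathbb T_K$ with a cube $Q$. By Theorem 1, $\operatorname{Var}\varphi(x)\le CK$. By (F1), for large $K$, we have $\max|\varphi|\le K^{2/3}$ with probability at least $1/2$. Letting $\varphi(0)$ range over $[0,1]$, the integral of the Gibbs weight over $\{\varphi\in\mathbb R^Q:|\varphi|\le2K^{2/3}\}$ is at least $Z_K/2$.

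Fix a small $\varepsilon>0$, and change variables to $\varphi'=\chi\varphi$, where
$$\chi(x)=\min\{1-\varepsilon,\ K^{-1}+K^{-3/4}\operatorname{dist}(x,\partial Q)\}$$
and $\partial Q$ is the inner boundary. For large $K$ we have $|\varphi'|\le\rho/2$ on $\partial Q$, and $|\varphi||\nabla\chi|\le\varepsilon\rho$. By convexity, for edges $e=(x,i)$ inside $Q$,
$$V_i(\nabla\varphi'(e))\le V_i(\nabla\varphi(e))+C(1-\chi(x)).$$
The Jacobian is at least $\exp(-C\varepsilon K^d-o(K^d))$. So the partition function of $Q$ with boundary heights in $[-\rho/2,\rho/2]$ is at least $Z_K\exp(-C\varepsilon K^d-o(K^d))$.

Pack copies of $Q$ into $\mathbb T_N\setminus\{0\}$, and restrict all remaining heights to $[-\rho/2,\rho/2]$. This gives $\limsup_N\sigma_N\le\sigma_K+C\varepsilon+o_K(1)$. Take the lower limit in $K$ and let $\varepsilon\to0$. ∎

**Comparison with a tame sequence.** On $\mathbb T_N$ take $M=N^{d+1}$. Let $\tilde\mu_{N,u}$ and $\tilde\sigma_N$ correspond to $\tilde V^{(M)}$. If $u_N\to u\in I$, recentring at $u_N$ gives a tame sequence.

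We have $V^{(M)}\le V$, with equality almost everywhere on the set where $|(V^{(M)})'|<M$. Under the measure with potential $V^{(M)}$, Lemma 4 and Markov's inequality show that equality holds on all edges with probability $1-O(N^d/M)$. Mollification changes the Hamiltonian by $O(N^d/M)$. Therefore
$$\|\tilde\mu_{N,u}-\mu_{N,u}\|_{TV}\to0,\qquad \tilde\sigma_N(u)-\sigma_N(u)\to0.\tag{7.2}$$

**Proof of Theorem 2.** Let $G$ be a test observable. By (2.1), the derivative of $v\mapsto E_{\tilde\mu_{N,v}}G(v+\eta)$ in direction $p$ equals
$$E\sum_e\frac{\partial G}{\partial\eta_e}\nabla\Pi\ell_p(e)-\operatorname{Cov}(G,T(\ell_p)),$$
where all objects are recentred at $v$.

This derivative is bounded along every sequence $v_N\to u\in I$. For the first term, use (5.3). In the covariance, $T(\ell_p)$ is translation invariant, so we may replace $G$ by its average over the torus. That average has variance $O(N^{-d})$, while (2.3) gives $\operatorname{Var}T(\ell_p)\le\mathcal B(\Pi\ell_p,\Pi\ell_p)\le CN^d$.

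Now let $u_N$ and $u_N'$ both tend to $u$. By the mean value theorem, every test observable has asymptotically the same expectation under the two measures. By Lemma 9 with $F=1$, along a common subsequence the two sequences have the same $b$ and $\gamma_R$, and hence the same $A$. Proposition 11 shows that $D^2\tilde\sigma_N(u_N)$ is bounded and that
$$D^2\tilde\sigma_N(u_N)-D^2\tilde\sigma_N(u_N')\to0.$$

Thus the Hessians $D^2\tilde\sigma_N$ are locally bounded and equicontinuous on $I$. By Arzelà–Ascoli, every subsequence has a further subsequence along which they converge locally uniformly. By Lemma 12 and (7.2), $\tilde\sigma_N\to\sigma$ pointwise. Taylor's formula shows that $\sigma$ is $C^2$ and that each such limit is $D^2\sigma$.

Consequently, the form $A$ in Proposition 11 equals $D^2\sigma(u)$ for every subsequence of $\tilde\mu_{N,u}$. In particular $D^2\sigma(u)$ is positive definite. ∎

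**Proof of Theorem 3.** Part (a) follows from Proposition 11, the identity $A=D^2\sigma(u)$, and (7.2).

For (b), limit points exist by tightness of the gradients. Let $\nu$ be one, and let $L_n\to\infty$. Choose $N_n$ from the sequence defining $\nu$, with $N_n/L_n\to\infty$, so large that the laws of $X_{L_n}(f)$ under $\nu$ and $\mu_{N_n,u}$ are within Lévy distance $1/n$. Apply (7.2) and Proposition 11 in the second setting. ∎
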